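\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ka}{\varkappa}
\newcommand{\al}{\widehat\alpha}
\newcommand{\si}{\widehat\sigma}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Periodic Maxwell and Dirac operators]{On the spectrum of the periodic Maxwell and Dirac operators with discontinuous coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of the Maxwell operator
$$
\wh M(E,H)=(i\varepsilon^{-1}\curl H,\,-i\mu^{-1}\curl E),\qquad x\in\R^3,
$$
is proved to be absolutely continuous for every periodic array of disjoint dielectric balls. The lattice, the centers, the radii, and the contrasts of $\varepsilon$ and $\mu$ are arbitrary. The same is proved for scalar periodic coefficients $\varepsilon,\mu\in C^q$, $q>3/4$. Both results follow from estimates for the Dirac operator with a complex quasimomentum. The first estimate also gives the absolute continuity of the spectrum of the periodic magnetic Dirac operator with $\delta$-shell potentials on spheres.
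\end{abstract}

\maketitle

Most proofs of the absolute continuity of periodic spectra use the complex quasimomenta of Thomas [1]. For the magnetic Dirac operator in dimension $n\geq3$, Birman and Suslina [2] obtained such a result from Sobolev's theorem [3]. Danilov [4] proved it for continuous matrix potentials and for a much wider class of magnetic potentials, and later admitted unbounded potentials [5]. For the Maxwell operator, Morame [6] proved absolute continuity for smooth scalar $\varepsilon$ and $\mu$, and Suslina [7] replaced smoothness by integrability conditions on the second derivatives. These proofs turn the derivatives of $\varepsilon$ and $\mu$ into potentials. They do not apply to the media from which photonic crystals are made, where $\varepsilon$ jumps at the surface of each inclusion; see [8,9] for a discussion of the problem. The difficulty is a real one. With matrix coefficients that are H\"older continuous of every order less than one, there are compactly supported solutions of a scalar divergence form equation [10] and of the Maxwell system [11]. Friedlander [12] treated variable leading coefficients of scalar operators under a mirror symmetry, and generic coefficients are considered in [13]. Potentials supported on hypersurfaces were studied in [14] for the Schr\"odinger operator, where they are of lower order.

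We prove absolute continuity for the standard model of a three-dimensional photonic crystal, a periodic array of balls, with no assumption of symmetry or of small contrast. We know of no earlier result of this kind for discontinuous leading coefficients in dimension three. We also show that isotropic media of the class $C^q$, $q>3/4$, have no eigenvalues, so that the examples in [10,11] have no isotropic counterparts in this range. Interfaces of general shape are not covered, and the condition imposed on the magnetic potential in [4] is not weakened.
\vskip 0.2cm

{\bf 1.} All periodic functions below have a common period lattice $\Lambda\subset\R^3$, and $\Lambda^*$ is the reciprocal lattice. We fix a locally finite $\Lambda$-invariant family of open balls $B_j$ with centers $c_j$, radii $r_j$, and pairwise disjoint closures. The family may be empty. Balls that differ by a vector of $\Lambda$ carry the same data. We write $S_j=\partial B_j$, $S=\bigcup S_j$, and $\nu=(x-c_j)/|x-c_j|$. The traces of $u$ on $S_j$ are $u^{\rm in}$ and $u^{\rm out}$.

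The Maxwell operator $\wh M$ acts in the subspace of $L^2(\varepsilon\,dx)\oplus L^2(\mu\,dx)$ defined by $\dv\varepsilon E=\dv\mu H=0$.
\vskip 0.2cm

{\bf Theorem 1.} {\it Let $\varepsilon$ and $\mu$ be positive scalar periodic functions that satisfy one of the following conditions:

1. there are positive periodic $\varepsilon_0,\mu_0\in C^1(\R^3)$ and constants $s_j,s_j'>0$ such that $(\varepsilon,\mu)=(s_j\varepsilon_0,s_j'\mu_0)$ in $B_j$ and $(\varepsilon,\mu)=(\varepsilon_0,\mu_0)$ outside the balls;

2. $\varepsilon,\mu\in C^q(\R^3)$ for some $q>3/4$.

\noindent Then the spectra of $\wh M$ and of $-\dv\varepsilon\nabla$ are absolutely continuous.}
\vskip 0.2cm

Let $\al_1,\al_2,\al_3$ be anticommuting Hermitian $M\times M$ matrices with $\al_l^2=\wh I$, and put $\al(\xi)=\sum\xi_l\al_l$. As in [4], ${\mathcal L}^{(0)}$ and ${\mathcal L}^{(1)}$ consist of the matrices that commute, respectively anticommute, with all the $\al_l$. The matrices of ${\mathcal N}={\mathcal L}^{(0)}+{\mathcal L}^{(1)}$ commute with all products $\al_l\al_m$. We consider the expression
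$$
\wh D=\wh D_0-\al(A)+\wh V,\qquad \wh D_0=-i\al(\nabla). \eqno(1)
$$
Here $\wh V:\R^3\to{\mathcal N}$ is periodic, bounded, and continuous outside $S$. The function $A:\R^3\to\R^3$ is periodic and continuous, with mean value $A_0$, and satisfies Danilov's condition. This means that there are $\gamma\in\Lambda\setminus\{0\}$, $h>0$, and an even finite signed measure ${\mathfrak m}$ on $\R$ with $\int e^{ips}d{\mathfrak m}(s)=1$ for $|p|\leq2\pi h$, such that
$$
\max_{x}\ \max_{\omega\perp\gamma,\ |\omega|=1}\ \biggl|\int_\R d{\mathfrak m}(s)\int_0^1A(x-\xi\gamma-s\omega)\,d\xi-A_0\biggr|<\frac{\pi}{|\gamma|}. \eqno(2)
$$
By [4, proof of Theorem 3], this holds if $A\in H^q_{\rm loc}$ with $2q>1$, or if the Fourier series of $A$ converges absolutely.
\vskip 0.2cm

{\bf Theorem 2.} {\it Let $M=4$, $\wh V=\wh V^*$, and let $\wh\beta\in{\mathcal L}^{(1)}$ be Hermitian with $\wh\beta^2=\wh I$. Let $\wh W_j=\eta_j+\tau_j\wh\beta$, where $\eta_j,\tau_j\in\R$ and $\eta_j^2-\tau_j^2\neq\pm4$. Define $\wh D+\sum\wh W_j\delta_{S_j}$ by expression $(1)$ on the functions $u\in H^1(\R^3\setminus S)$ with
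$$
-i\al(\nu)(u^{\rm out}-u^{\rm in})+\tfrac12\wh W_j(u^{\rm out}+u^{\rm in})=0\quad\text{on }S_j.
$$
Then the spectrum of this operator is absolutely continuous.}
\vskip 0.2cm

The excluded values are the known exceptional ones [15]. For $\eta_j^2-\tau_j^2=-4$ the interior of $B_j$ splits off and produces eigenvalues, and the value $4$ is critical for self-adjointness.

Theorem 2 and the first case of Theorem 1 are instances of one transmission problem,
$$
u^{\rm out}=(p_j+\wh Y_j(\nu))\,u^{\rm in}\quad\text{on }S_j. \eqno(3)
$$
We write $\RE\wh X=(\wh X+\wh X^*)/2$ and assume the following.

(T1) $\wh Y_j(\nu)=\al(\nu)\wh Z_j(\nu)$ with a smooth ${\mathcal N}$-valued function $\wh Z_j$.

(T2) $\wh Y_j(\nu)^2=p_j^2-d_j$. Here $p_j$ and $d_j$ are constant real diagonal matrices that commute with the $\al_l$ and with $\wh Y_j(\nu)$; moreover, $p_j$ is invertible and $d_j>0$.

(T3) There is an invertible $\wh C_j\in{\mathcal N}$, commuting with $p_j$ and $d_j$, such that $\max_\nu\|\RE\,\wh C_jp_j^{-1}\wh Y_j(\nu)\wh C_j^{-1}\|<1$.

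For $\zeta\in{\mathbb C}^3$ we put $\wh D(\zeta)=e^{-i(\zeta,x)}\wh De^{i(\zeta,x)}$ and define $\wh D_0(\zeta)$ in the same way. These operators act on periodic functions, whose norms are taken in $L^2$ over a cell.
\vskip 0.2cm

{\bf Theorem 3.} {\it Assume $(2)$ and {\rm(T1)--(T3)}, and let $A_0=0$, $e=\gamma/|\gamma|$. There are $c>0$ and $\ka_0$ such that
$$
\|\wh D(k+i\ka e)\phi\|\geq c\,\|\phi\|
$$
for all $\ka\geq\ka_0$, all $k\in\R^3$ with $(k,\gamma)=\pi$, and all periodic piecewise $H^1$ functions $\phi$ that satisfy $(3)$. The derivatives are taken outside $S$.}
\vskip 0.2cm

With no balls, this is the three-dimensional case of the estimate in [4], apart from the explicit constant given there. The second case of Theorem 1 requires potentials that grow with $\ka$.
\vskip 0.2cm

{\bf Theorem 4.} {\it There are $c>0$ and $R_0$, depending only on $\Lambda$ and $M$, with the following property. Let $R\geq R_0$, and let $\wh V:\R^3\to{\mathcal N}$ be measurable and periodic with $\|\wh V\|_{L^\infty}\leq R^{1/4}\ln^{-3}R$. Then there is $\zeta=k+i\ka e$, where $k\in\R^3$, $|e|=1$, and $R\leq\ka\leq2R$, such that the operator $\wh L=|\wh D_0(\zeta)|$ satisfies $\wh L\geq cR^{-1/2}$ and
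$$
\|\wh L^{-1/2}\,i\al(e)(\wh D_0(\zeta)+\wh V)\phi\|\geq\tfrac12\|\wh L^{1/2}\phi\| \eqno(4)
$$
for all periodic $\phi\in H^1_{\rm loc}$.}
\vskip 0.2cm

Theorem 3 is proved in Sections 2 and 3, and Theorem 4 in Section 4. To deduce Theorems 1 and 2 we use the standard form of the Thomas argument [9,16]. Suppose that the fibers of a periodic operator are $\wh H(k)=\wh H(0)+\sum k_l\wh b_l$, where $\wh H(0)$ is self-adjoint with compact resolvent and the $\wh b_l$ are bounded and self-adjoint. Then the operator has no singular continuous spectrum, and each of its eigenvalues is an eigenvalue of $\wh H(\zeta)$ for all $\zeta\in{\mathbb C}^3$.
\vskip 0.2cm

{\bf Proof of Theorem 2.} Self-adjointness for one sphere is proved in [15]. A partition of unity carries it over to the array and to the fiber operators, whose domain does not depend on $k$ and is compactly embedded in $L^2$. Put $\Delta=\eta_j^2-\tau_j^2$. The condition on $S_j$ has the form (3) with
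$$
p_j=\frac{4-\Delta}{4+\Delta},\qquad\wh Y_j=-\frac{4i}{4+\Delta}\,\al(\nu)\wh W_j,\qquad d_j=1 .
$$
For $\wh C_j=e^{s\wh\beta}$ the norm in (T3) equals $4|\tau_j\cosh2s-\eta_j\sinh2s|/|4-\Delta|$. Its infimum over $s\in\R$ is zero if $\Delta\geq0$, and is $4|\Delta|^{1/2}/(4+|\Delta|)<1$ if $\Delta<0$. A shift of $k$ removes $A_0$, and the spectral parameter can be included in $\wh V$. It remains to apply Theorem 3. \hfill$\square$
\vskip 0.2cm

{\bf Proof of Theorem 1.} We use Picard's extended operator [17],
$$
(\varphi,E,H,\varphi')\mapsto i\bigl(\dv\varepsilon E,\ \nabla\varphi+\varepsilon^{-1}\curl H,\ \nabla\varphi'-\mu^{-1}\curl E,\ \dv\mu H\bigr),
$$
which is self-adjoint in $L^2(dx)\oplus L^2(\varepsilon dx)\oplus L^2(\mu dx)\oplus L^2(dx)$. It contains $\wh M$ as a direct summand, and its square contains $-\dv\varepsilon\nabla$. Its fibers have the form described above; for the compactness of the resolvent see [17,18]. It therefore suffices to find, for each $\lambda\in\R$, a vector $\zeta=k+i\ka e$ for which every solution of the eigenvalue equation of the form $e^{i(\zeta,x)}\times$(periodic) is zero. By the norm of such a function we mean the norm of its periodic factor.

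Taking the divergence of the second equation, we find for $E'=\nabla\varphi$ that
$$
\curl E'=0,\qquad\dv\varepsilon E'=-\lambda^2\varphi,\qquad\|\varphi\|\leq\ka^{-1}\|E'\|. \eqno(5)
$$
The same holds for $H'=\nabla\varphi'$ with $\mu$ in place of $\varepsilon$. Once $\varphi=\varphi'=0$ is known, the remaining equations are
$$
i\curl E=-\lambda\mu H,\qquad i\curl H=\lambda\varepsilon E,\qquad\dv\varepsilon E=\dv\mu H=0. \eqno(6)
$$

We write these systems in Dirac form (compare [19]). Let $\si(F)=\sum F_l\si_l$, where the $\si_l$ are the Pauli matrices. For a positive Lipschitz function $b$, the matrix $X=b^{1/2}\si(F)$ satisfies
$$
\si(\nabla)X+\tfrac12X\si(\nabla\ln b)=b^{-1/2}\dv(bF)+ib^{1/2}\si(\curl F). \eqno(7)
$$
This follows from $\si(\nabla)\si(F)=\dv F+i\si(\curl F)$. We let $\al_l$ act on $2\times2$ matrices, and on tuples of them, as left multiplication by $\si_l$. Right multiplications and scalar couplings between the members of a tuple then belong to ${\mathcal L}^{(0)}$.

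{\it Case 1.} The fields are piecewise $H^1$ [18]. For $F=E$ or $E'$, take $b=\varepsilon_0$. The tangential part of $F$ is continuous across $S_j$, and $(F^{\rm out},\nu)=s_j(F^{\rm in},\nu)$. Hence
$$
X^{\rm out}=\frac{s_j+1}2X^{\rm in}+\frac{s_j-1}2\,\si(\nu)X^{\rm in}\si(\nu).
$$
This is a condition (3) with $p_j=(s_j+1)/2$, $d_j=s_j$, and $\wh C_j=\wh I$. The same applies to $H$ and $H'$ with $\mu_0$ and $s_j'$. Take $A=0$ and any $\gamma$. By (5), (7), and Theorem 3, we have $\|E'\|\leq C\ka^{-1}\|E'\|$. Thus $\varphi=0$ for large $\ka$, and likewise $\varphi'=0$. By (6) and (7), the pair of matrices that corresponds to $(E,H)$ solves a homogeneous equation (1) with $M=8$. It vanishes by Theorem 3.

{\it Case 2.} We may assume $q<1$. Let $a$ be $\varepsilon$ or $\mu$. A Littlewood--Paley decomposition gives $\ln a=f_1+f_2$, where $|\nabla f_1|\leq CR^{1-q}$, $|f_2|\leq CR^{-q}$, and all frequencies of $f_2$ exceed $30R$. We use (7) with $b=e^{f_1}$. With $\varrho=e^{f_2}-1=f_2+O(R^{-2q})$,
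$$
b^{-1/2}\dv(bF)=b^{-1/2}\dv(aF)-\dv(\varrho b^{1/2}F)-\tfrac12\varrho\,(\nabla f_1,b^{1/2}F).
$$
Collect the matrices for $E',H',E,H$ in one tuple. Let $\wh V$ consist of the right multiplications in (7) and the coupling in (6). It does not depend on $\zeta$, and $\|\wh V\|_{L^\infty}\leq CR^{1-q}$. For large $R$ we choose $\zeta$ by Theorem 4.

Let $\phi$ be the periodic factor of the tuple for $(E',H',0,0)$. Then
$$
i\al(e)(\wh D_0(\zeta)+\wh V)\phi=F_0+\sum_l(\partial_l+i\zeta_l)(\wh b_l\phi),\qquad\|F_0\|\leq CR^{1-2q}\|\phi\|.
$$
Each $\wh b_l$ is the sum of a matrix function of size $O(R^{-q})$ with frequencies exceeding $30R$ and one of size $O(R^{-2q})$. Write $\phi=\phi^-+\phi^+$, where $\phi^-$ contains the harmonics with $|k+2\pi N|\leq10R$. On the other harmonics $\wh L\geq|k+2\pi N|/2$, so the equation gives $\|\phi^+\|\leq CR^{-q}\|\phi\|$. The low frequency part of $\wh b_l\phi$ therefore has norm at most $CR^{-2q}\|\phi\|$. It follows that the function $i\al(e)(\wh D_0(\zeta)+\wh V)\phi^-$ has a low frequency part of norm at most $CR^{1-2q}\|\phi\|$ and a high frequency part of norm at most $CR^{1-q}\|\phi\|$. By (4),
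$$
\|\phi^-\|\leq CR^{1/4}\bigl(R^{1/4}R^{1-2q}+R^{-1/2}R^{1-q}\bigr)\|\phi\|.
$$
Since $q>3/4$, we get $\phi=0$ for large $R$. Hence $\varphi=\varphi'=0$, and the same argument applies to $(0,0,E,H)$. \hfill$\square$
\vskip 0.2cm

{\bf 2.} The proof of Theorem 3 has three steps. Kelvin's method of images moves the discontinuity from each sphere to its equatorial plane, where it becomes an accretive operator. (The use of positivity on a plane of symmetry goes back to [12].) As $\ka\to\infty$, this operator acts like multiplication by a positive function. Finally, that function is removed by solving $\bar\partial$-equations in the planes through $e$, as is done for magnetic potentials in [3,4].

Put $T=|\gamma|$ and $x=te+y$, where $y\in e^\perp=\R^2$. In this section and the next, the unknown functions satisfy $w(t+T,y)=-w(t,y)$. We write $\|w\|$ for the norm in $L^2((0,T)\times\R^2)$ and $\|w(t)\|$ for the norm in $L^2(\R^2)$. We have
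$$
e^{\ka t}\,i\al(e)\wh D\,e^{-\ka t}=\partial_t+\wh Q+\wh U,
$$
where
$$
\wh Q=\wh{\mathcal D}-\ka,\qquad\wh{\mathcal D}=\al(e)\al(\nabla_y),\qquad\wh U=i\al(e)(\wh V-\al(A)).
$$
The operator $\wh{\mathcal D}$ is self-adjoint in $L^2(\R^2)$ and commutes with constant matrices from ${\mathcal N}$. Its symbol is $|\xi|(2\wh\Pi_\omega-\wh I)$, where $\omega=\xi/|\xi|$ and $\wh\Pi_\omega=\frac12(\wh I+i\al(e)\al(\omega))$ is an orthogonal projection. For $\wh Z\in{\mathcal N}$ and $a\in\R^3$,
$$
\wh\Pi_\omega\al(e)\wh Z\,\wh\Pi_\omega=0,\qquad\wh\Pi_\omega\,i\al(e)\al(a)\wh\Pi_\omega=\bigl(i(e,a)+(\omega,a)\bigr)\wh\Pi_\omega. \eqno(8)
$$
\vskip 0.2cm

{\bf Theorem 5.} {\it Under the assumptions of Theorem 3 there is a constant $C_0$ with the following property. For every $L>0$ and all $\ka\geq\ka_0(L)$,
$$
\|w\|\leq C_0\|(\partial_t+\wh Q+\wh U)w\|
$$
for all piecewise $H^1$ functions $w$ that satisfy $(3)$ and vanish for $|y|>L$.}
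\vskip 0.2cm

{\bf Proof of Theorem 3.} Apply Theorem 5 to $w=\psi(y/L)e^{i(k,x)}\phi$, where $\psi$ is a nonzero smooth function supported in the unit disc. For large $L$ this gives
$$
L^2\|\phi\|^2\leq C\bigl(L^2\|\wh D(k+i\ka e)\phi\|^2+\|\phi\|^2\bigr)
$$
with $C$ independent of $L$. Now fix $L$ with $L^2>2C$. \hfill$\square$
\vskip 0.2cm

We turn to Theorem 5. Choose slightly larger concentric balls $B_j'$ that still have disjoint closures. Let $t_j=(c_j,e)$, and let $D_j$ and $D_j'$ be the sections of $B_j$ and $B_j'$ by the plane $t=t_j$. Put
$$
\theta_j(x)=r_j^2|x-c_j|^{-2},\qquad x^*=c_j+\theta_j(x)(x-c_j).
$$
Let $\chi_j\in C_0^\infty(B_j')$ be radial, with $0\leq\chi_j\leq1$, $\chi_j(x^*)=\chi_j(x)$, and $\chi_j=1$ near $S_j$. We define
$$
(\wh X_ju)(x)=\chi_j(x)\theta_j(x)\wh Y_j(\nu)u(x^*),\qquad\rho_j=d_jp_j^{-2}>0 .
$$
The operator $\wh X_j$ interchanges the two sides of $S_j$, preserves the half-spaces $t\gtrless t_j$, and acts on functions on the plane $t=t_j$. By (T2), $p_j^{-2}\wh X_j^2=\chi_j^2(1-\rho_j)$.

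The differential of the inversion is $\theta_j$ times the reflection in $\nu^\perp$, and this reflection sends $\al(\xi)$ to $-\al(\nu)\al(\xi)\al(\nu)$. Hence the chain rule and (T1) give
$$
|\wh D_0\wh X_ju(x)|\leq C\bigl(|\wh D_0u|+|u|\bigr)(x^*). \eqno(19)
$$
On the plane $t=t_j$ the matrix $\al(\nu)$ anticommutes with $\al(e)$, and the same calculation gives
$$
\wh{\mathcal D}\wh X_jf=\theta_j\wh X_j\wh{\mathcal D}f+O(|f(y^*)|). \eqno(20)
$$

Given $w$, put $u=e^{-\ka t}w$ and $v=e^{\ka t}\widetilde u$. Here $\widetilde u=u$ outside the balls $B_j'$, while in $B_j'$
$$
\widetilde u=\begin{cases}
u,&t>t_j,\ x\notin B_j,\\
p_j^{-1}(d_ju+\wh X_ju),&t>t_j,\ x\in B_j,\\
u-\wh X_ju,&t<t_j,\ x\notin B_j,\\
p_ju,&t<t_j,\ x\in B_j.
\end{cases}
$$
Let $\Sigma$ be the union of the spheres $S_j$ and the closures of the discs $D_j'$, and let $\Sigma_\delta$ be its $\delta$-neighborhood.
\vskip 0.2cm

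{\bf Lemma 1.} {\it Let $F=(\partial_t+\wh Q+\wh U)w$. The following assertions hold with constants independent of $\ka$ and $L$.

1. The function $v$ is of class $H^1$ off the closed discs $D_j'$, and $C^{-1}\|w\|\leq\|v\|\leq C\|w\|$.

2. Off these discs, $(\partial_t+\wh Q+\wh U')v=F'+F''$. Here $\wh U'=i\al(e)(\wh V'-\al(A))$, where $\wh V'$ is ${\mathcal N}$-valued, bounded, and continuous outside $\Sigma$. For all small $\delta>0$,
$$
\|F'\|\leq C\|F\|,\qquad\|F''\|\leq C\|v\|_{L^2(\Sigma_\delta)}+Ce^{-c\ka\delta^2}\|v\|.
$$

3. On $D_j'$ we have $v(t_j+0)=\wh{\mathcal B}_jv(t_j-0)$, where $\wh{\mathcal B}_j=b_j+p_j^{-1}\wh X_j$. Here $b_j=\rho_j+\chi_j^2(1-\rho_j)$ in $D_j$ and $b_j=1$ outside $D_j$.

4. $\RE(\wh C_j\wh{\mathcal B}_jf,\wh C_jf)\geq c\|f\|^2$ for all $f\in L^2(\R^2)$.}
\vskip 0.2cm

{\bf Proof.} We omit the index of the ball in $p$, $d$, $\wh Y$, $\wh X$, $\theta$, $\chi$, $\rho$, $b$, and $\wh C$. By (3) and (T2), $(p-\wh Y)u^{\rm out}=du^{\rm in}$. So both traces of $\widetilde u$ equal $u^{\rm out}$ on the upper hemisphere, and both equal $pu^{\rm in}$ on the lower one. This gives the $H^1$ regularity.

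The term $\wh Xu$ is used only on the set $\Omega$ where $(\theta-1)(t-t_j)>0$. In $v$ it appears with the factor
$$
e^{\ka(t-t^*)}=e^{-\ka(\theta-1)(t-t_j)}\leq1 .
$$
Off $\Omega$ we have $v=\wh mw$, where $\wh m$ is piecewise constant with values $1$, $p^{-1}d$, and $p$. If $x\in\Omega$, then $x^*\notin\Omega$. The map $w\mapsto v$ is therefore triangular, and assertion 1 follows.

Put $\wh V'=\wh m\wh V\wh m^{-1}$. By (19), the difference $(\partial_t+\wh Q+\wh U')v-\wh mF$ is supported in $\Omega\cap\operatorname{supp}\chi$, where it is at most
$$
Ce^{-\ka(\theta-1)(t-t_j)}\bigl(|F|+|v|\bigr)(x^*).
$$
The exponential does not exceed $e^{-c\ka\delta^2}$ when $x^*\notin\Sigma_\delta$. This proves assertion 2.

Let $\one_i$ and $\one_o$ be the indicators of $D_j$ and of its complement in the plane. Then
$$
v(t_j+0)=(\one_o+p^{-1}d\,\one_i+p^{-1}\wh X\one_o)w(t_j),\qquad v(t_j-0)=(\one_o+p\one_i-\wh X\one_i)w(t_j).
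$$
The inverse of the last operator is $\one_o+p^{-1}\one_i+p^{-1}\wh X\one_i$. Multiplying, we obtain assertion 3.

The map $f\mapsto\theta f(y^*)$ is a unitary involution of $L^2(\R^2)$ that commutes with $\chi$ and with functions of $\nu$. Let $n_0<1$ be the maximum in (T3), and let $f'=\wh Cf$. Then
$$
|\RE(\wh Cp^{-1}\wh Xf,\wh Cf)|\leq n_0\bigl(\|\chi\one_if'\|^2+\|\one_of'\|^2\bigr).
$$
In $D_j$ we have $b-n_0\chi^2=\rho(1-\chi^2)+(1-n_0)\chi^2\geq c$. Assertion 4 follows. \hfill$\square$
\vskip 0.2cm

{\bf 3.} Fix $L$ and consider a sequence $\ka\to\infty$, together with functions $w=w_\ka$ such that $\|v\|=1$ and $\|F'\|\leq1$. Theorem 5 will be proved once we show that
$$
\limsup\|F'\|\geq c_0, \eqno(21)
$$
where $c_0>0$ depends neither on the sequence nor on $L$. We pass to subsequences freely. All symbols $o(1)$ refer to $\ka\to\infty$, and the constants $C$ may now depend on $L$.

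Up to translations by $\gamma$, only finitely many balls $B_j'$ meet the set $|y|\leq L$. From now on only these balls are considered. We call the numbers $t_j$ (mod $T$) the {\it levels}, and write $v^\pm$ for the traces of $v$ at a level. By Lemma 1, $f=(\partial_t+\wh Q)v$, computed between the levels, satisfies $\|f\|\leq C$. We put $\wh P_m=\one(|\wh Q|\leq m)$.
\vskip 0.2cm

{\bf Lemma 2.} {\it We have $\sup_t\|v(t)\|+\|\,|\wh Q|^{1/2}v\|\leq C$. At each level,
$$
\|\one(\wh Q>m)v^-\|+\|\one(\wh Q<-m)v^+\|\leq Cm^{-1/2}. \eqno(22)
$$}

{\bf Proof.} Suppose that $(\partial_t+\wh Q)z=g$ on an interval $(s,t)$, and let $m\geq0$. Duhamel's formula gives
$$
\|\one(\wh Q\geq m)z(t)\|\leq e^{-m(t-s)}\|z(s)\|+\min\{(t-s)^{1/2},m^{-1/2}\}\|g\|. \eqno(23)
$$
The same bound holds for $\one(\wh Q\leq-m)z(s)$, with $z(t)$ on the right.

Let $\psi_j$ be a smooth function that equals $1$ on $B_j'$ and is supported in a slightly larger ball. We regard $z=\psi_jv$ as a compactly supported function on $\R\times\R^2$. Its only jump is $z^+=\wh{\mathcal B}_jz^-$ at $t=t_j$, and elsewhere $\|(\partial_t+\wh Q)z\|\leq C$. By (23),
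$$
\|\one(\wh Q\geq0)z^-\|+\|\one(\wh Q<0)z^+\|\leq C .
$$
Since $\wh C_j$ commutes with $\wh Q$, assertion 4 of Lemma 1 gives
$$
c\|z^-\|^2\leq\RE(\wh C_jz^+,\wh C_jz^-)\leq C(\|z^+\|+\|z^-\|)\leq C\|z^-\|.
$$
Thus $\|z^\pm\|\leq C$, and (23), used in both directions, shows that $\sup_t\|z(t)\|\leq C$. The function $(1-\sum\psi_j)v$ has no jumps, and (23) bounds it in the same way, starting from sections on which its norm is bounded. This proves $\sup_t\|v(t)\|\leq C$.

Applying (23) between consecutive levels gives (22). On the same intervals,
$$
\frac12\frac d{dt}(\operatorname{sign}\wh Q\,v,v)+(|\wh Q|v,v)=\RE(\operatorname{sign}\wh Q\,f,v).
$$
Integration in $t$ bounds $\|\,|\wh Q|^{1/2}v\|$. \hfill$\square$
\vskip 0.2cm

Fix $\vartheta\in C_0^\infty(0,\infty)$ with $0\leq\vartheta\leq1$ and $\vartheta=1$ on $[1/2,2]$. For $a\in C_0^\infty(\R^2\times S^1)$, let $\Op(a)$ be the pseudodifferential operator on $\R^2$ with the symbol $a(y,\xi/|\xi|)\vartheta(|\xi|/\ka)$. Put $\wh Q_0=|\nabla_y|-\ka$. If $m\leq\ka/4$, then on the range of $\wh P_m$ we have $\wh Q=\wh Q_0$, and the Fourier multiplier $\wh\Pi_\omega$ is the identity. The semiclassical calculus [20, Chapters 4 and 5] gives
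$$
\begin{gathered}
\|\Op(a)\|\leq\max\|a\|+o(1),\qquad\bigl(\Op(a)\Op(b)-\Op(ab)\bigr)\wh P_m=o(1),\\
[\wh Q_0,\Op(a)]=\Op\bigl(-i(\omega,\nabla_y)a\bigr)+o(1).
\end{gathered} \eqno(24)
$$
These relations hold in the operator norm, uniformly for bounded sets of symbols.
\vskip 0.2cm

{\bf Lemma 3.} {\it Let ${\mathcal C}_\delta$ be the $\delta$-neighborhood of a circle in $\R^2$. For every fixed $m$,
$$
\lim_{\delta\to0}\limsup_{\ka\to\infty}\|\one_{{\mathcal C}_\delta}\wh P_m\|=0,\qquad\lim_{\delta\to0}\limsup_{\ka\to\infty}\|v\|_{L^2(\Sigma_\delta)}=0 .
$$
In particular, $F''=o(1)$.}
\vskip 0.2cm

{\bf Proof.} Let $\phi\in C_0^\infty({\mathcal C}_{2\delta})$ satisfy $0\leq\phi\leq1$ and $\phi=1$ on ${\mathcal C}_\delta$. Let $\psi\in C_0^\infty(\R^2)$ equal $1$ near the circle, and put $a=\psi(y)\int_{-\infty}^0\phi(y+s\omega)\,ds$. A line meets ${\mathcal C}_{2\delta}$ in a set of length $O(\delta^{1/2})$. Hence $a=O(\delta^{1/2})$ and $(\omega,\nabla_y)a=\phi+O(\delta^{1/2})$. For a unit vector $g$ in the range of $\wh P_m$, relations (24) give
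$$
(\phi g,g)\leq|([\wh Q_0,\Op(a)]g,g)|+C\delta^{1/2}+o(1)\leq C(1+m)\delta^{1/2}+o(1).
$$
This proves the first assertion.

By Lemma 2, $\|v-\wh P_mv\|\leq Cm^{-1/2}$. For all but finitely many $t$, the section of $\Sigma_\delta$ at height $t$ lies in neighborhoods of finitely many circles, whose width tends to zero with $\delta$. Since $\sup_t\|v(t)\|\leq C$, the second assertion follows from the first by dominated convergence in $t$. \hfill$\square$
\vskip 0.2cm

We call a bounded sequence $g=g_\ka$ in $L^2(\R^2)$

{\it tight} if $\lim_{m\to\infty}\limsup_\ka\|g-\wh P_mg\|=0$;

{\it low} if $\one(\wh Q\geq-m)g=o(1)$ for every $m$;

{\it high} if $\one(\wh Q\leq m)g=o(1)$ for every $m$.

\noindent Sequences of different types are asymptotically orthogonal. Constant matrices from ${\mathcal N}$ preserve each type. So does multiplication by a bounded scalar function $\phi$ with bounded gradient. Indeed, $\|[\wh Q,\phi]\|\leq\|\nabla\phi\|_{L^\infty}$, and the Fourier representation of $\eta$ gives
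$$
\|[\eta(\wh Q/m),\phi]\|\leq C_\eta\,m^{-1}\|\nabla\phi\|_{L^\infty}\qquad\text{if }\eta'\in C_0^\infty(\R). \eqno(25)
$$
By Lemma 3, a tight sequence does not concentrate near a circle.
\vskip 0.2cm

{\bf Lemma 4.} {\it Let $g$ be tight, and let $\phi$ be a smooth function that vanishes near $\partial D_j$. Then $\wh X_j\phi g$ is low if $\phi$ is supported in $D_j$, and high if $\phi$ is supported outside $D_j$.}
\vskip 0.2cm

{\bf Proof.} We may assume that $\phi$ has compact support and, by approximation, that $g=\wh P_mg$ for a fixed $m$. Then $\|\wh Q\phi g\|\leq C$. By (20), the function $z=\wh X_j\phi g$ satisfies $(\theta_j-\wh{\mathcal D}/\ka)z=O(\ka^{-1})$.

Suppose that $\phi$ is supported outside $D_j$. Then $\theta_j\geq1+3\delta$ on the support of $z$ for some $\delta>0$. Replace $\theta_j$ by a smooth bounded function $\theta$ with bounded gradient that agrees with it there and satisfies $\theta\geq1+2\delta$ everywhere. Let $\eta$ be smooth, equal to $1$ on $(-\infty,1+\delta/2]$ and to $0$ on $[1+\delta,\infty)$. Put $z'=\eta(\wh{\mathcal D}/\ka)z$. By (25), $(\theta-\wh{\mathcal D}/\ka)z'=O(\ka^{-1})$. On the other hand, $((\theta-\wh{\mathcal D}/\ka)z',z')\geq\delta\|z'\|^2$. Hence $z'=o(1)$, and $z$ is high. In the other case $\theta_j<1$ on the support of $z$, and the inequalities are reversed. \hfill$\square$
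\vskip 0.2cm

After passing to a subsequence, we may assume that $\|\wh P_mv^\pm\|$ converges for every integer $m$ and every level. Choose $m_\ka\to\infty$, with $m_\ka\leq\ka/4$, so slowly that
$$
\|\wh P_{m_\ka}v^\pm\|\to\lim_m\lim_\ka\|\wh P_mv^\pm\|.
$$
We write $\wh P=\wh P_{m_\ka}$ and $g=\wh Pv$. The traces $g^\pm$ are then tight. By Lemma 2, $\|g-v\|\to0$, the sequence $v^--g^-$ is low, and $v^+-g^+$ is high.
\vskip 0.2cm

{\bf Lemma 5.} {\it At each level, $g^+=\prod_j\rho_j^{\one_{D_j}}g^-+o(1)$, where the product is taken over the discs at that level.}
\vskip 0.2cm

{\bf Proof.} Multiplication by a smooth partition of unity in the plane preserves the three types. We can therefore consider one disc at a time, and we omit its index. Away from the discs $D_j'$ we have $v^+=v^-$, and the assertion follows from asymptotic orthogonality.

Let $\epsilon>0$. By Lemma 3, there are smooth cutoffs $\phi_i$ and $\phi_o$, supported inside and outside $D$ and vanishing near $\partial D$, such that $g_i=\phi_ig^-$ and $g_o=\phi_og^-$ satisfy
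$$
\|\one_Dg^--g_i\|+\|(1-\one_D)g^--g_o\|\leq\epsilon
$$
for large $\ka$. Put $z=g_i+g_o-p^{-1}\wh Xg_i$. Using $p^{-2}\wh X^2=\chi^2(1-\rho)$, we find
$$
\wh{\mathcal B}z=\rho g_i+g_o+p^{-1}\wh Xg_o .
$$
By Lemma 4, the difference $v^--z$ is within $\epsilon$ of a low sequence. Its image
$$
\wh{\mathcal B}(v^--z)=(g^+-\rho g_i-g_o)+(v^+-g^+-p^{-1}\wh Xg_o) \eqno(26)
$$
is the sum of a tight and a high sequence. Assertion 4 of Lemma 1 now gives $\|v^--z\|^2\leq C\epsilon+o(1)$. The two terms in (26) are asymptotically orthogonal, so $\|g^+-\rho g_i-g_o\|^2\leq C\epsilon+o(1)$. It remains to let $\epsilon\to0$. \hfill$\square$
\vskip 0.2cm

We now remove the jumps and the magnetic potential. Let $\bar\partial_\omega=\partial_t-i(\omega,\nabla_y)$, and write $a_\omega=i(e,a)+(\omega,a)$ for $a\in\R^3$. For $\delta\in(0,1)$, let $\phi_j\in C_0^\infty(\R^2)$ satisfy $0\leq\phi_j\leq1$ and coincide with $\one_{D_j}$ outside the $\delta$-neighborhood of $\partial D_j$.
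\vskip 0.2cm

{\bf Lemma 6.} {\it There is a diagonal matrix function $\Phi(t,y,\omega)$ with the following properties. It commutes with the $\al_l$, is $T$-periodic in $t$, and is smooth up to the boundary between consecutive levels. At each level
$$
\Phi^+-\Phi^-=-\sum_j\phi_j\ln\rho_j, \eqno(27)
$$
where the sum is over the discs at that level. Between the levels $\bar\partial_\omega\Phi$ is scalar, and
$$
|\bar\partial_\omega\Phi+A_\omega|\leq\widetilde\theta\pi/T,\qquad\|e^{\pm\Phi}\|\leq C_1 . \eqno(28)
$$
The constants $\widetilde\theta<1$ and $C_1$ do not depend on $L$ or $\delta$.}
\vskip 0.2cm

{\bf Proof.} Let ${\mathcal E}(t,s)=(2T)^{-1}\cot(\pi(t-is)/T)$ and
$$
\Phi_j=-\ln\rho_j\int_\R{\mathcal E}(t-t_j,s)\,\phi_j(y-s\omega)\,ds .
$$
This is a Cauchy integral with a smooth density. It is smooth up to $t=t_j$ from both sides, has the jump $-\phi_j\ln\rho_j$ there, and satisfies $\bar\partial_\omega\Phi_j=0$ elsewhere. Moreover,
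$$
\RE{\mathcal E}(t,s)=\frac1{2T}\,\frac{\sin(2\pi t/T)}{\cosh(2\pi s/T)-\cos(2\pi t/T)} .
$$
Hence $\int_{|s|\geq s_0}|\RE{\mathcal E}|\,ds\leq Ce^{-2\pi s_0/T}$, uniformly in $t$ and $s_0\geq0$. Thus $\RE\Phi_j$ is bounded and decays exponentially with the distance from $y$ to the disc. The number of balls (mod $\gamma$) over a unit square of the $y$-plane is bounded. Therefore $\sum_j\RE\Phi_j$ is bounded independently of $L$ and $\delta$.

For the magnetic part we follow [4]. Let $A'$ be a real trigonometric polynomial with zero mean that is uniformly close to $A$. Let $\widetilde A'(x,\omega)$ be the average of $A'$ that appears in (2). The Fourier coefficient of $A'-\widetilde A'$ with index $N\in\Lambda^*$ vanishes if $(N,\gamma)=0$ and $|(N,\omega)|\leq h$. For all other $N$, the symbol $2\pi(i(N,e)+(N,\omega))$ of $\bar\partial_\omega$ has modulus at least $2\pi\min\{h,1/T\}$. So the equation $\bar\partial_\omega\Psi=-(A'-\widetilde A')_\omega$ has a solution that is a trigonometric polynomial with coefficients continuous in $\omega$. Inequality (2) is strict. We can therefore choose $A'$, and then smooth the coefficients in $\omega$, so that $|\bar\partial_\omega\Psi+A_\omega|\leq\widetilde\theta\pi/T$ with $\widetilde\theta<1$. We put $\Phi=\Psi+\sum\Phi_j$. \hfill$\square$
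\vskip 0.2cm

{\bf Proof of Theorem 5.} Let $\epsilon>0$. By Lemmas 3 and 5, we can fix $\delta$ so that
$$
\Bigl\|g^+-\prod_j\rho_j^{\phi_j}g^-\Bigr\|\leq\epsilon+o(1) \eqno(29)
$$
at each level. Let $\psi\in C_0^\infty(\R^2)$ satisfy $0\leq\psi\leq1$ and equal $1$ on a large disc that contains the supports of all the $v(t)$ in its interior.

Choose a smooth $T$-periodic function $\wh U''=i\al(e)(\wh V''-\al(A''))$, compactly supported in $y$, with $\wh V''\in{\mathcal N}$. We require that $|A''-A|\leq\epsilon$ near $\operatorname{supp}\psi$ and that $\|(\wh U'-\wh U'')v\|\leq C\epsilon$ for large $\ka$. This is possible by Lemma 3, because $\wh V'$ is bounded and is continuous outside $\Sigma$. By (8) and the pseudodifferential calculus,
$$
\wh P\wh U''g=-\wh P\Op(A''_\omega)g+o(1)=-\Op(A''_\omega)g+o(1).
$$
For the second equality, note that $\Op(A''_\omega)$ is a sum of products of smooth functions and scalar Fourier multipliers. It therefore has a bounded commutator with $\wh Q$, while $\|g-\wh P_mg\|\leq Cm^{-1/2}$. Applying $\wh P$ to the equation in Lemma 1, we obtain between the levels
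$$
(\partial_t+\wh Q_0)g=\wh PF'+\Op(A''_\omega)g+r,\qquad\|r\|\leq C\epsilon+o(1).
$$

Put $z=\Op(\psi e^\Phi)g$. The terms that contain $\nabla\psi$ are $o(1)$, because $g-v=o(1)$. So (24) and (28) give
$$
\|(\partial_t+\wh Q_0)z\|\leq C_1\|F'\|+(\widetilde\theta\pi/T)\|z\|+C\epsilon+o(1).
$$
By (27) and (29), the jumps of $z$ satisfy $\|z^+-z^-\|\leq C\epsilon+o(1)$. The constants multiplying $\epsilon$ do not depend on $\epsilon$ or $\delta$.

The function $z$ is antiperiodic in $t$, so its frequencies are odd multiples of $\pi/T$. Since $\wh Q_0$ is self-adjoint, expansion in a Fourier series in $t$ gives
$$
\|z\|\leq\frac T\pi\|(\partial_t+\wh Q_0)z\|+C\sum_{\rm levels}\|z^+-z^-\|.
$$
Consequently, $(1-\widetilde\theta)\|z\|\leq(T/\pi)C_1\|F'\|+C\epsilon+o(1)$. Finally, $\Op(\psi e^{-\Phi})z=v+o(1)$, and so $1\leq C_1\|z\|+o(1)$. Letting $\ka\to\infty$ and then $\epsilon\to0$, we obtain (21) with $c_0=\min\{1,\pi(1-\widetilde\theta)/(TC_1^2)\}$. Theorem 5 is proved. \hfill$\square$
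\vskip 0.2cm

{\bf 4.} The quasimomentum in Theorem 4 is found by averaging. Averaging over complex frequencies was used for the Calder\'on problem by Haberman and Tataru [21] and by Haberman [22].
\vskip 0.2cm

{\bf Proof of Theorem 4.} Choose $\ka\in[R,2R]$, $e\in S^2$, and $k$ in a cell of $2\pi\Lambda^*$ independently and uniformly. For fixed $\ka$ and $e$, the expected number of points $\xi\in k+2\pi\Lambda^*$ in a set is proportional to its volume.

Write $\xi=\xi_ee+|\xi_\perp|\omega$, where $\omega=\omega(\xi)\perp e$. On the harmonic that corresponds to $\xi$, the operator $\wh{\mathcal G}=i\al(e)\wh D_0(\zeta)$ is a normal matrix. Its eigenvalue is $i\xi_e+|\xi_\perp|-\ka$ on the range of $\wh\Pi_\omega$ and $i\xi_e-|\xi_\perp|-\ka$ on the kernel. The modulus $G(\xi)$ of the first eigenvalue is the distance from $\xi$ to the circle $\{\ka\omega:\omega\perp e,\ |\omega|=1\}$. For $m\leq R/10$ the set $\{G<m\}$ has volume $O(Rm^2)$. Hence, for a small $c$, we have $\wh L=|\wh{\mathcal G}|\geq m_0=cR^{-1/2}$ with probability at least $3/4$. The operator $\wh L^{-1/2}\wh{\mathcal G}\wh L^{-1/2}$ is then unitary. It remains to show that $\|\wh L^{-1/2}\wh U\wh L^{-1/2}\|\leq1/2$ with probability at least $1/2$, where $\wh U=i\al(e)\wh V$.

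For $m=2^lm_0\leq R/100$, $l\geq0$, let $\wh E_m=\one(m\leq\wh L<2m)$. Let $m_*$ be the next number of this form, and put $\wh E_{m_*}=\one(\wh L\geq m_*)$. There are $O(\ln R)$ projections. It suffices to prove that
$$
{\mathbb E}\,(mm')^{-1/2}\|\wh E_m\wh U\wh E_{m'}\|\leq CR^{-1/4}\|\wh V\|_{L^\infty}, \eqno(30)
$$
because the sum of these expectations is then $O(1/\ln R)$, and Markov's inequality applies.

If $mm'\geq cR^{1/2}/100$, then (30) is obvious. This covers the blocks that involve $m_*$. For the other blocks we may assume $m\leq m'\leq R/100$, since the case $m>m'$ is symmetric. We estimate the Hilbert--Schmidt norm. Only the ranges of the projections $\wh\Pi_\omega$ occur in these blocks. Let $n=2\pi N$, $N\in\Lambda^*$. By (8), the matrix element that links $\xi$ and $\xi+n$ has norm at most
$$
C\|\wh V_{-N}\|\,|\omega(\xi)-\omega(\xi+n)|\leq C\|\wh V_{-N}\|\,|n|/R,
$$
where the $\wh V_N$ are the Fourier coefficients of $\wh V$. We claim that for $n\neq0$
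$$
{\mathbb E}\,\#\{\xi:G(\xi)<2m,\ G(\xi+n)<2m'\}\leq CRm^2(m'/|n|)^2 . \eqno(31)
$$
Given (31), Parseval's identity shows that the expected square of the Hilbert--Schmidt norm is at most $C(mm')^2R^{-1}\|\wh V\|_{L^\infty}^2$. Since $mm'\leq CR^{1/2}$, this yields (30).

To prove (31), note that the conditions imply $G(\ka\omega+n)<4m'$, where $\omega=\omega(\xi)$. The expectation is thus at most $CRm^2$ times the probability of this inequality for a uniformly distributed orthonormal pair $(e,\omega)$. Put $a=(n,e)/|n|$ and $b=(n,\omega)/|n|$. The inequality forces $|n|\leq5R$ and
$$
|a|\leq\frac{4m'}{|n|},\qquad\Bigl|b+\frac{|n|}{2\ka}\Bigr|\leq\frac{10m'}{|n|} . \eqno(32)
$$
There is nothing to prove if $|n|\leq100m'$, so let $|n|>100m'$.

The pair $(a,b)$ has the density $(2\pi)^{-1}(1-a^2-b^2)^{-1/2}$. If $|n|\leq R$, the rectangle (32) lies in the disc $a^2+b^2\leq1/2$, and its probability is $O((m'/|n|)^2)$. If $|n|>R$, the first condition in (32) has probability at most $4m'/|n|$. The second forces $|b|\geq1/10$, and for fixed $(e,\omega)$ it confines $\ka$ to an interval of length $O(m')$. The probability is again $O((m'/|n|)^2)$. This proves (31) and the theorem. \hfill$\square$

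\end{document}
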